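\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\Lg{\mathfrak L}
\def\cT{\mathcal T}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
\def\cG{\mathcal G}
\def\cD{\mathcal D}
\def\cV{\mathcal V}
\def\sL{\mathsf L}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}

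\title{A Kronecker limit formula for adjoint $L$-functions for $\GSp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We express the logarithmic derivative at $s=1$ of the degree ten adjoint $L$-function of a Hilbert--Siegel cusp form of genus two and weight three as a difference of two heights of algebraic cycles. The formula holds under two local conditions, modulo logarithms of primes and up to an absolute constant. We also prove a formula of the same kind for twists of the standard $L$-function by CM quadratic characters.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $\chi$ be an odd quadratic Dirichlet character. The value $L(1,\chi)$ counts elliptic curves with complex multiplication, and the Kronecker limit formula turns the next Taylor coefficient into their Faltings height. For the adjoint $L$-function of $\GSp_4$, the value at $s=1$ is understood. Chen--Ichino \cite{CI} and Chen \cite{Chen} related it to the Petersson norm of a generic cusp form, and exact formulas are now known in great generality \cite{FM,LMM}. Here we give an arithmetic meaning to the next coefficient.

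Let $F$ be a totally real field of degree $d\geq2$. Let $\pi$ be a cuspidal automorphic representation of ${\rm PGSp}_4(\A_F)$ generated by a holomorphic cusp form of parallel weight $3$, and let $\Psi$ be its transfer to $\GL_4(\A_F)$. We assume throughout that there are distinct finite places $u_0,u_1$ such that
\begin{itemize}
\item $\Psi_{u_0}$ is square-integrable and $\Psi_{u_1}$ is supercuspidal.
\end{itemize}
Let $E/F$ be any CM extension split at $u_0$ and $u_1$, with quadratic character $\eta$. We use two projective Shimura varieties:
\begin{itemize}
\item a threefold $X$, attached to a unitary group for $E/F$ of signature $(3,1)$, with its canonical bundle;
\item a fourfold $Y$, attached to a quadratic space of signature $(4,2)$ and discriminant character $\eta$, with its tautological bundle.
\end{itemize}
Two middle-dimensional cycles $Z_1,Z_2$ on $X\times X$ or on $Y$ which meet properly have an arithmetic intersection number $\<Z_1,Z_2\>$ against the metrized line bundle (see \S\,\ref{SS:heights}). Without a choice of integral model, it is well defined modulo
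\[
\Lg=\sum_{p}\Qb\cdot\log p\subset\C .
\]
We write $\equiv$ for congruence modulo $\Lg$. When the geometric intersection number $(Z_1\cdot Z_2)$ is non-zero, we put
\[
h(Z_1,Z_2)=\frac{\<Z_1,Z_2\>}{(Z_1\cdot Z_2)}\in\C/\Lg .
\]
In \S\,\ref{SS:Hecke} and \S\,\ref{SS:special} we define \emph{$\pi$-admissible} Hecke correspondences $\cT$ on $X$ and \emph{$\pi$-admissible} pairs of special cycles on $Y$. Roughly, the cycles are cuspidal at $u_1$, meet properly, and have a non-zero intersection number which comes from the $\pi$-part of the cohomology. Let $\Delta\subset X\times X$ be the diagonal.

\begin{thm}\label{T:main}
There is a constant $c$, independent of $F$, $\pi$, $E$ and all other choices, with the following property. For suitable $X$ and $Y$ there exist a $\pi$-admissible correspondence $\cT$ and a $\pi$-admissible pair $(Z_1,Z_2)$, and for all such cycles
\[
\frac1d\cdot\frac{L'(1,\pi,\Ad)}{L(1,\pi,\Ad)}\equiv h(\Delta,\cT)-h(Z_1,Z_2)+c .
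\]
\end{thm}

In particular, the difference of the two heights does not depend on the field $E$. The second height is computed by an arithmetic inner product formula at the edge of the critical strip.

\begin{thm}\label{T:std}
For suitable $Y$ there exists a $\pi$-admissible pair. There is an absolute constant $c_Y$ such that every $\pi$-admissible pair satisfies
\[
h(Z_1,Z_2)\equiv\frac1d\cdot\frac{L'(1,\pi,\std\otimes\eta)}{L(1,\pi,\std\otimes\eta)}+c_Y .
\]
\end{thm}

\begin{rmk}
R.~Chen, Lu and W.~Zhang \cite{CLZ} predict that $\<\Delta,\cT\>$ on a Shimura variety is governed by logarithmic derivatives of adjoint $L$-functions. They have announced a proof for unitary Shimura curves, and Wang \cite{Wang} has proved an analogue over function fields. For a Siegel threefold, their prediction would give $L'(1,\pi,\Ad)$ by a single height. We do not prove that prediction. Theorem \ref{T:main} reaches the same $L$-function on two other varieties, and one of its steps, Proposition \ref{P:Hecke}, is a weak form of their prediction for $X$. Theorem \ref{T:std} belongs to Kudla's program and is a genus two counterpart of the work of Bruinier--Burgos Gil--K\"uhn \cite{BBK} on Hilbert modular surfaces.
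\end{rmk}

\begin{rmk}
We do not determine the coefficients of the numbers $\log p$, which would require integral models. The constant $c$ involves logarithmic derivatives of certain fixed archimedean integrals, and we do not evaluate it. The field $F=\Q$ is excluded because $Y$ would not be compact. Higher weights are not treated.
\end{rmk}

\subsection{An outline of the proof}

The adjoint representation of ${\rm PGL}_4(\C)$ restricts to $\Ad\oplus\std$ on ${\rm PGSp}_4(\C)$. Accordingly, we first show that
\begin{equation}\label{E:outline}
h(\Delta,\cT)\equiv\frac1d\left(\frac{L'(1,\pi,\Ad)}{L(1,\pi,\Ad)}+\frac{L'(1,\pi,\std\otimes\eta)}{L(1,\pi,\std\otimes\eta)}\right)+c_X
\end{equation}
with an absolute constant $c_X$. For this we insert a mirabolic Eisenstein series into the relative trace formula for $\GL_4(E)/\GL_4(F)$, in the manner of Jacquet--Zagier \cite{JZ}. At $s=1$ we obtain the Lefschetz formula for $X$. The idea of comparing a relative trace formula on $\GL_n$ with the stable trace formula of a unitary group, and then differentiating, is that of \cite{CLZ}. In the derivative, the $L$-functions of tori give the heights of the fixed points, by a theorem of Yuan--Zhang \cite{YZ}. The archimedean term is matched with the Green current of $\Delta$: both are produced from the Calogero--Sutherland potential by the same function of the Casimir operator.

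It remains to remove the standard $L$-function, which is the role of Theorem \ref{T:std}. We restrict the derivative of a Siegel Eisenstein series on $\Sp_8$ at $s=\frac12$ to $\Sp_4\times\Sp_4$. By Garc\'ia--Sankaran \cite{GaS}, its Fourier coefficients compute star products of certain Green forms. Passing to Green currents with harmonic curvature adds an automorphic form which is orthogonal to all holomorphic cusp forms, and the sum is holomorphic. The doubling method then computes this sum.

We prove (\ref{E:outline}) in \S\,\ref{S:Hecke}, deduce Theorem \ref{T:main} in \S\,\ref{S:proof}, and prove Theorem \ref{T:std} in \S\,\ref{S:special}. Three local statements, Lemmas \ref{L:finite}, \ref{L:arch} and \ref{L:regular}, are postponed to \S\,\ref{S:local}.

\subsection{Notation}

We write $u$ for finite places and $v$ for real places of $F$, and $\A=\A_F$. All $L$-functions are taken without archimedean factors. We abbreviate
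\[
\ell(\,\cdot\,)=L'(1,\,\cdot\,)/L(1,\,\cdot\,).
\]
The symbols $c_0,c_1,\dots$ denote absolute constants. We call a function $R(s)$ \emph{elementary} if it is a rational function over $\Qb$ in finitely many $p^{-s/2}$ and is regular at the point $s_0\in\{\frac12,1\}$ under discussion. Then $R(s_0)\in\Qb$ and $R'(s_0)\in\Lg$. Thus omitting finitely many Euler factors does not change any of our numbers $\ell(\,\cdot\,)$ modulo $\Lg$.

Fix a CM type of $E$, and a Hecke character $\eta'$ of $E$ which extends $\eta$ and equals $z/|z|$ at each infinite place. Its values on finite ideles are algebraic.

Let $A$ be the $F$-variety of monic quartic polynomials over $E$ whose roots are non-zero and are permuted by $t\mapsto\bar t^{-1}$. If $\alpha\in A(F)$ is irreducible, then the field $E_\alpha=E[t]/(\alpha)$ has an involution which extends complex conjugation and inverts $t$. Let $F_\alpha$ be its fixed field and $\eta_\alpha$ the quadratic character of $E_\alpha/F_\alpha$.

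\subsection{Measures}\label{SS:measures}

The ring of integers $\mathfrak o_u$ of $F_u$ has volume $1$. On groups and symmetric spaces we use the measures given by invariant gauge forms over $F$. Densities of measures on $A(F_u)$ and $A(F_\infty)$ are taken with respect to a fixed gauge form on $A$. The letter $\Sigma$ denotes a sufficiently large finite set of places, containing the infinite ones, outside which all data are unramified.

\subsection{Heights}\label{SS:heights}

On a compact K\"ahler manifold, let $\sL,\Lambda$ be the Lefschetz operators, $\square=dd^*+d^*d$ the Laplacian, and $H$ the harmonic projection. We let $\square^{-1}$ vanish on harmonic forms. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\cG=4\pi\Lambda\square^{-1}$. For a closed $(p,p)$-current $\beta$, the K\"ahler identities give
\begin{equation}\label{E:Green}
dd^c\cG\beta+\beta=H\beta,\qquad H\cG\beta=0 .
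\end{equation}

Let $M$ be $X\times X$ or $Y$, defined over $k=E$ or $k=F$, with its invariant K\"ahler metrics. Let $\overline{\mathcal L}$ be the canonical bundle of the first factor $X$, or the tautological bundle $\overline\omega$ of $Y$. We use invariant hermitian metrics, normalized once and for all on the two symmetric domains. The absolute height $h(x)$ of $x\in M(\Qb)$ with respect to $\overline{\mathcal L}$ is well defined modulo $\Lg$.

For a cycle $Z$ with coefficients in $\Qb$, let $g_Z$ be a Green form of logarithmic type such that $dd^cg_Z+\delta_Z$ is harmonic and $Hg_Z=0$. If $Z_1\cdot Z_2=\sum_xn_x\,x$ is a proper intersection of dimension zero, we define
\begin{equation}\label{E:pairing}
\<Z_1,Z_2\>=\sum_xn_xh(x)+\frac1{2[k:\Q]}\sum_{k\hookrightarrow\C}\int_{Z_2(\C)}g_{Z_1}\wedge c_1(\overline{\mathcal L})\in\C/\Lg .
\end{equation}
On any regular projective model, this is the class of the Gillet--Soul\'e number $\widehat Z_1\cdot\widehat Z_2\cdot\widehat c_1(\overline{\mathcal L})/[k:\Q]$, see \cite{GiS}.

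\begin{lemma}\label{L:CM}
(1) If $x\in X(\Qb)$ is a special point attached to the norm one torus of a CM field $E_\alpha$, then $h(x)\equiv\frac1d(\ell(\eta_\alpha)-\ell(\eta))+c_1$.

(2) If $x\in Y(\Qb)$ is attached to an $F$-rational negative plane with discriminant character $\chi$, then $h(x)\equiv\frac1d\ell(\chi)+c_2$.
\end{lemma}

\begin{proof}
Automorphic line bundles have canonical models which are compatible with morphisms of Shimura data and with conjugation \cite{Milne}. So we may compute on Shimura varieties of tori.

Let $K/K_0$ be a CM extension with $K_0\neq\Q$ and quadratic character $\eta_K$. An embedding $\iota:K\to\C$ defines a Shimura datum on the norm one torus $K^1$. This datum maps to the adjoint datum of a quaternionic Shimura curve over $K_0$, whose quaternion algebra we take to be split at the finite places ramified in $K$. Let $\overline{\mathcal L}_K$ be the pull-back of the cotangent bundle of the curve. It is the automorphic bundle attached to the character $\iota$ of $K^1$, with a sign convention that we now fix. Yuan and Zhang \cite[Theorem 1.7]{YZ} show that its absolute height is congruent to $-L'(0,\eta_K)/([K_0:\Q]L(0,\eta_K))$. By the functional equation, this is congruent to
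\[
\ell(\eta_K)/[K_0:\Q]+c_0 .
\]

In case (2), the bundle $\overline\omega$ pulls back to $\overline{\mathcal L}_K$, where $K/F$ corresponds to $\chi$. In case (1), the cotangent space has the characters $\iota/\iota'$, where $\iota'$ runs over the three other embeddings of $E_\alpha$ which agree with $\iota$ on $E$. Hence the canonical bundle pulls back to $\overline{\mathcal L}_{E_\alpha}^{\,4}\otimes{\rm N}_{E_\alpha/E}^*\overline{\mathcal L}_E^{\,-1}$. In both cases the metrics agree up to an absolute factor. Since $[F_\alpha:\Q]=4d$, the lemma follows.
\end{proof}

\subsection{Adjoint $L$-functions}

The transfer $\Psi$ exists by \cite{Arthur}. It is cuspidal, of symplectic type and cohomological with trivial coefficients, and it is tempered by \cite{Caraiani}. Its base change $\Psi_E$ is cuspidal because $u_1$ splits. The two Asai $L$-functions of $\Psi_E$ are
\begin{equation}\label{E:factor}
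\begin{split}
L(s,\Psi_E,\As^+)&=L(s,\pi,\Ad)\,L(s,\pi,\std\otimes\eta)\,L(s,\eta),\\
L(s,\Psi_E,\As^-)&=L(s,\pi,\Ad\otimes\eta)\,L(s,\pi,\std)\,\zeta_F(s).
\end{split}
\end{equation}
At $s=1$, the factors in the first line are finite and non-zero, and the second line has a simple pole.

\section{Formula for heights of Hecke correspondences}\label{S:Hecke}

\subsection{Hecke correspondences}\label{SS:Hecke}

By \cite[\S\,2]{Clozel91}, there is a unitary group $U$ over $F$, attached to a division algebra of degree $4$ over $E$, with the following local forms. At $u_0$ it is the multiplicative group of a division algebra. At all other finite places it is quasi-split. It has signature $(3,1)$ at one real place and is compact at the others.

Let $X/E$ be its Shimura variety at a neat level. Above each real place $v$, the complex variety $X_v$ is the ball quotient for the inner form of $U$ which is unchanged at finite places and is non-compact exactly at $v$, see \cite{Milne}.

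A $\Qb$-valued Hecke function $f=f_{u_0}\otimes f_{u_1}\otimes f^{u_0u_1}$ on $U(\A_f)$ defines a cycle $\cT=\cT(f)$ on $X\times X$. We call $\cT$ \emph{$\pi$-admissible} if:
\begin{itemize}
\item[(X1)] $f_{u_0}$ is supported on regular elements;
\item[(X2)] $f_{u_1}$ is a cusp form on $U(F_{u_1})=\GL_4(F_{u_1})$;
\item[(X3)] at almost all split $u$, the spherical Hecke algebra acts on the image of $\cT$ in $H^*(X)$ through the character attached to $\Psi_u$;
\item[(X4)] $(\Delta\cdot\cT)\neq0$.
\end{itemize}
Until \S\,\ref{SS:Asai} we assume only (X1) and (X2). By (X1), a rational element with a conjugate in the support of $f$ has an irreducible characteristic polynomial $\alpha$. Hence $\cT$ meets $\Delta$ transversally, in special points. Let $n(\alpha)\in\Qb$ be the total coefficient of the fixed points with polynomial $\alpha$.

Let $O_u(\alpha,f_u)$ be the density of the push-forward of $f_u\,dg$ to $A(F_u)$, where $U(\mathfrak o_u)$ is given volume $1$ for $u\notin\Sigma$. It is a normalized stable orbital integral. For fixed $\alpha$, it equals $L_u(1,\eta_\alpha)$ for almost all $u$. Put
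\[
O(\alpha,f)=\prod_uL_u(1,\eta_\alpha)^{-1}O_u(\alpha,f_u),
\]
and extend this linearly in $f$.

We give the ball the metric defined by the trace form of $\mathfrak u(3,1)$. Let
\[
\Omega=\sum_{i,j}E_{ij}E_{ji}-\tfrac14\Big(\sum_iE_{ii}\Big)^2
\]
be the Casimir operator of $\mathfrak{sl}_4$. On a product over the real places, $\Omega$ denotes the sum of these operators. By Kuga's lemma, $\square=-\Omega$.

Let $P$ be a properly supported invariant pseudodifferential operator on forms on the ball, which preserves degrees. It is given by convolution with a compactly supported distribution on ${\rm U}(3,1)$ with values in ${\rm End}(\wedge\mathfrak p_\C^*)$. Take the supertrace of this distribution, place it at $v$, and take Haar probability measures at the other real places. We write $O_v(P)$ for the push-forward to $A(F_\infty)$, and $O_v(\alpha,P)$ for its density at a separable $\alpha$. The distribution is conormal to the maximal compact subgroup, which is transversal to the regular conjugacy classes. Therefore this density is smooth and is given by orbital integrals.

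For a pseudodifferential operator $P$ on $X_v$, let $\Str_v(\cT P)$ be the integral of its kernel over $\cT$. This is defined by transversality. It is the usual supertrace if $P$ is smoothing.

\begin{lemma}\label{L:trace}
(1) There is a constant $C_v>0$, depending only on the measures, such that for invariant $P$ as above
\[
\Str_v(\cT P)=C_v\sum_{\alpha}L(1,\eta_\alpha)\,O(\alpha,f)\,O_v(\alpha,P).
\]
The sum is finite. For $P=1$, the term of $\alpha$ is the total coefficient of the fixed points on $X_v$ with polynomial $\alpha$.

(2) On $X_v\times X_v$ we have $\frac12\int_\cT g_\Delta\wedge c_1(\overline{\mathcal L})=4\Str_v(\cT\sL\Lambda\square^{-1})$.
\end{lemma}

\begin{proof}
(1) The quotient is compact, so unfolding the kernel gives the usual sum of volumes times orbital integrals over rational conjugacy classes. For irreducible $\alpha$, the centralizer is the norm one torus of $E_\alpha/F_\alpha$. It has Tamagawa number $2$ and satisfies the Hasse principle. The Galois invariants of its dual torus are $\{\pm1\}$ and lie in the center of the dual group, so its Kottwitz group is trivial. By \cite[\S\S\,6 and 9]{Kottwitz}, each adelic conjugacy class with polynomial $\alpha$ contains exactly one rational class. Collecting these classes gives the formula. The Jacobians relating the local quotient measures to the densities disappear by the product formula. For $P=1$, the kernel is $\delta_\Delta$ and each fixed point has index $1$.

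(2) The operators $\Lambda$ and $\square$ have the same effect on $\delta_\Delta$ in either variable. Hence the current $\cG\delta_\Delta$ on $X_v\times X_v$ is the kernel of the operator $\cG$ on $X_v$. Its wave front set lies in the conormal bundle of $\Delta$. The same is true of a form $g_\Delta$ constructed on the blow-up of $\Delta$. By (\ref{E:Green}) and the Hodge decomposition, the two currents differ by $\partial\beta+\bar\partial\beta'$, where $\beta$ and $\beta'$ satisfy the same wave front condition. So they have the same integral over $\cT$ against a closed form.

At the origin of the ball, the K\"ahler form is $i\sum dz_j\wedge d\bar z_j$, and $c_1(\overline{\mathcal L})=-4\,dd^c\log(1-|z|^2)$ is $2/\pi$ times this form. The constant is therefore $\frac12\cdot4\pi\cdot\frac2\pi=4$.
\end{proof}

\subsection{Local zeta integrals}\label{SS:zeta}

Let $S=\{\gamma\in{\rm Res}_{E/F}\GL_4:\gamma\bar\gamma=1\}$, on which $\GL_4(E)$ acts by $\gamma\mapsto g\gamma\bar g^{-1}$. For a row vector $\xi\in F^4$, put
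\[
\delta(\gamma,\xi)=\det(\xi,\xi\gamma,\xi\gamma^2,\xi\gamma^3),\qquad
\epsilon_s(\gamma,\xi)=\eta'\big(\delta(\gamma,\xi)\det\gamma^{-2}\big)\,|\delta(\gamma,\xi)|_E^{(s-1)/2}.
\]
We use the same formulas at each place. Note that $\bar\delta=\delta\cdot\det\gamma^{-3}$, and that $\delta(g^{-1}\gamma g,\xi g)=\det g\cdot\delta(\gamma,\xi)$ for $g\in\GL_4(F)$.

For $\phi_u\in C_c^\infty(S(F_u)\times F_u^4)$, let $Z_u(\alpha,s,\phi_u)$ be the density of the push-forward of $\phi_u\epsilon_s\,d\gamma\,d\xi$ to $A(F_u)$. For $u\notin\Sigma$ we divide the measure by the volume of $\GL_4(\mathfrak o_u)$.

Where $\delta\neq0$, the fiber over $\alpha$ is a single free orbit of $\GL_4(F_u)$. If $(\gamma,\xi)$ lies in this orbit, then up to a Jacobian
\begin{equation}\label{E:orbit}
Z_u(\alpha,s,\phi_u)=\epsilon_{s+1}(\gamma,\xi)\int_{\GL_4(F_u)}\phi_u(g^{-1}\gamma g,\xi g)\,\eta(\det g)|\det g|^s\,dg .
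\end{equation}
For separable $\alpha$, the integral along the centralizer of $\gamma$ is a Tate integral. Hence $Z_u(\alpha,s,\phi_u)/L_u(s,\eta_\alpha)$ is elementary if $\phi_u$ is $\Qb$-valued. For the unit function and a fixed $\alpha$, this ratio is $1$ for almost all $u$.

We say that $\phi_u$ \emph{matches} $f_u$ if $Z_u(\alpha,1,\phi_u)=O_u(\alpha,f_u)$ for all separable $\alpha$. We call $\phi_u=\psi_u\otimes\Phi_u$ \emph{simple} if $\Phi_u$ is the characteristic function of a neighborhood of $e=(0,0,0,1)$ which is sufficiently small in terms of $\psi_u$.

\begin{lemma}\label{L:finite}
(1) If $u\neq u_0$ is split, then $\epsilon_1$ is a character of $\det\gamma$ on $S(F_u)=\GL_4(F_u)$, and $f_u$ is matched by a multiple of $\epsilon_1^{-1}f_u\otimes\Phi_u$ for any $\Phi_u$ with non-zero integral.

(2) At $u_0$, every $f_{u_0}$ with regular support is matched by a simple $\phi_{u_0}$ with regular elliptic support, and conversely.

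(3) If $u$ is not split, every $f_u$ is matched by a simple $\phi_u$, and conversely.

(4) The unit functions match for almost all $u$.

In each case, $\Qb$-valued functions can be matched with $\Qb$-valued functions.
\end{lemma}

\begin{proof}
See \S\,\ref{SS:finite}.
\end{proof}

Now consider a real place. For a polynomial with roots $t_j=e^{i\theta_j}$ on the unit circle, put
\[
D=\prod_{i<j}|t_i-t_j|,\qquad\cV=\sum_{i\neq j}|t_i-t_j|^{-2}.
\]
Let $m$ be the push-forward to $A(\R)$ of the Haar probability measure of ${\rm U}(4)$. It is a multiple of $D^2d\theta$. Let $S_c={\rm U}(4)/{\rm O}(4)\subset S(\R)$ be the set of symmetric unitary matrices. Put
\[
\phi^\circ=\overline{\delta(\gamma,\xi)}\,\det\gamma^{2}\,e^{-\pi|\xi|^2}\,d_c\gamma,
\]
where the invariant measure $d_c\gamma$ on $S_c$ is normalized so that $\phi^\circ\epsilon_1\,d\xi$ has mass $1$. Over $F_\infty$ we take the products of the objects $D$, $m$ and $\phi^\circ$, and the sum $\cV=\sum_v\cV_v$. We write $m(\alpha)$ for the density of $m$.

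By a \emph{multiplier} we mean a function
\[
\mu(x)=\int_\R\widehat\mu(r)\cos(r\sqrt{-x})\,dr,\qquad\widehat\mu\in C_c^\infty(\R),\quad\mu(0)=1,\quad\mu'(0)=0 .
\]
Put $\mu_1(x)=(\mu(x)-1)/x$. The distribution $\phi^\circ$ is finite under the maximal compact subgroup of $\GL_4(E_\infty)$. So it can be viewed as a section of a vector bundle on the Riemannian symmetric space, where $\Omega$ is of Laplace type. By finite propagation speed, $\mu(\Omega)\phi^\circ$ lies in $C_c^\infty(S(F_\infty))\otimes\cS(F_\infty^4)$. Let $Z_\infty(\alpha,s,\mu)$ be the density of the push-forward of $\epsilon_s\cdot\mu(\Omega)\phi^\circ$.

\begin{lemma}\label{L:arch}
(1) At each real place, $\phi^\circ$ is isotypic under ${\rm U}(4)$. The functions $g\mapsto\eta'(\det g)\phi^\circ(g^{-1}\gamma\bar g,\xi)$ have the type of highest weight $(3,1,-1,-3)$.

(2) For separable $\alpha$ we have $Z_\infty(\alpha,1,\mu)=m(\alpha)=\frac14O_v(\alpha,1)$, and
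\[
Z_\infty'(\alpha,1,\mu)=(dc_3+\log D)\,m(\alpha)+\sum_vO_v\big(\alpha,\sL\Lambda\,\mu_1(-\square)\big).
\]
\end{lemma}

\begin{proof}
See \S\,\ref{SS:arch}.
\end{proof}

\subsection{The relative trace formula}

Choose a $\Qb$-valued $\phi_f$ which matches $f$ as in Lemma \ref{L:finite}. Then $\phi_f\otimes\mu(\Omega)\phi^\circ$ is a finite sum of functions $\psi\otimes\Phi$. For each of them, put
\[
K_\psi(g)=\eta'(\det g)\sum_{\gamma\in S(F)}\psi(g^{-1}\gamma\bar g),\qquad g\in\GL_4(\A_E).
\]
Let $I_\mu(s)$ be the corresponding sum of the integrals
\[
\int_{\GL_4(F)\backslash\GL_4(\A)}K_\psi(g)\sum_{\xi\in F^4\smallsetminus0}\Phi(\xi g)\,|\det g|^s\,dg .
\]
After integration over the center, this is the integral of $K_\psi$ against a mirabolic Eisenstein series.

\begin{prop}\label{P:RTF}
(1) For a suitable Haar measure, we have a finite sum
\[
I_\mu(s)=\sum_\alpha L(s,\eta_\alpha)\,R_\alpha(s)\,Z_\infty(\alpha,s,\mu),
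\]
where $R_\alpha$ is elementary, independent of $\mu$, and satisfies $R_\alpha(1)=O(\alpha,f)$.

(2) We have $I_\mu(s)=\sum_\Pi\mu(x_\Pi)I_\Pi(s)$. Here $\Pi$ runs over cuspidal representations of $\GL_4(\A_E)$ such that $L(s,\Pi,\As^-)$ has a pole at $1$, the number $x_\Pi\leq0$ is the eigenvalue of $\Omega$, and $I_\Pi$ is independent of $\mu$. The sum and its derivative converge absolutely at $s=1$.

(3) Only finitely many $\Pi$ with $x_\Pi=0$ contribute. For these,
\begin{equation}\label{E:spectral}
I_\Pi(s)=J(s)^d\,\frac{L(s,\Pi,\As^+)}{L(1,\Pi,\As^+)}\,C'R_\Pi(s),
\end{equation}
where $R_\Pi$ is elementary, $C'\neq0$ is independent of $\Pi$, and $J(s)$ is a fixed function, holomorphic at $s=1$.
\end{prop}

\begin{proof}
(1) Finitely many $\alpha$ meet the support of $\psi$, and they are irreducible because of $u_0$. For such an $\alpha$, the elements $\gamma\in S(F)$ with polynomial $\alpha$ form one conjugacy class. Its centralizer $F_\alpha^\times$ acts simply transitively on $F^4\smallsetminus0$. So for ${\rm Re}(s)>1$ the integral unfolds to the product of the integrals (\ref{E:orbit}). The Jacobians and the factors $\epsilon_{s+1}$ have product $1$.

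(2) The function $K_\psi$ has uniform moderate growth, and it is cuspidal by (X2). Hence it is rapidly decreasing modulo the center, and its spectral expansion converges in the Schwartz topology. We may therefore integrate and differentiate term by term. By Hilbert's Theorem 90, the inner product of $K_\psi$ with a cusp form unfolds to an integral of periods over $\GL_4(\A)$ against $\eta\circ\det$. These periods vanish unless $L(s,\Pi,\As^-)$ has a pole at $1$. In that case $L(s,\Pi,\As^+)$ is finite and non-zero at $1$. The type in Lemma \ref{L:arch}-(1) occurs in $\wedge^6\mathfrak p_\C$ for ${\rm SL}_4(\C)$. So Kuga's lemma gives $x_\Pi\leq0$, with equality only if $\Pi$ is cohomological with trivial coefficients.

(3) There are finitely many such $\Pi$ of a given level. At each infinite place, they all have the same component, namely the generic unitary representation with trivial infinitesimal character. We now use three standard Euler factorizations \cite{Flicker}, \cite[\S\,3]{Zhang2}. The integral against the Eisenstein series gives $L^\Sigma(s,\Pi,\As^+)$. The period gives the residue of $L^\Sigma(s,\Pi,\As^-)$ at $1$. The Petersson product gives the residue of
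\[
L^\Sigma(s,\Pi\times\Pi^\vee)=L^\Sigma(s,\Pi,\As^+)L^\Sigma(s,\Pi,\As^-).
\]
Thus, for a pure tensor, $I_\Pi(s)$ is a constant independent of $\Pi$, times $L^\Sigma(s,\Pi,\As^+)/L^\Sigma(1,\Pi,\As^+)$, times the product over $\Sigma$ of the local factors
\begin{equation}\label{E:local character}
J_u(s)=\sum_j\mathcal Z_u(s,W_j,\Phi_u)\,\beta_u\big(\Pi_u^\vee(\tilde\psi_u)W_j^\vee\big).
\end{equation}
Here $W_j$ and $W_j^\vee$ are dual bases of Whittaker functions for the mirabolic pairing, $\mathcal Z_u$ is Flicker's zeta integral, $\beta_u$ is the local period, and $\tilde\psi_u$ is a lift of $\eta'\psi_u$ to the group.

The finite part of $\Pi$ is defined over $\Qb$, see \cite{Clozel90}. By the asymptotic expansion of Whittaker functions, each of the three local integrals at a finite place is a finite sum of convergent geometric series and their derivatives, with algebraic data (compare \cite[\S\,5]{Chen}). Hence $J_u(s)$ is elementary. The factor at a real place is independent of $\Pi$. It equals a fixed function $J(s)$ once the additive character of $E_v/F_v$ is rescaled to $e^{2\pi i\,{\rm Im}\,z}$. The rescalings at all real places together contribute a constant times an elementary function.
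\end{proof}

Fix $v$. By Lemmas \ref{L:trace}-(1) and \ref{L:arch}-(2), we have $4C_vI_\mu(1)=(\Delta\cdot\cT)$. Replace $\mu(x)$ by the multiplier $\mu(x)\mu(tx)$ and let $t\to\infty$. Dominated convergence gives
\begin{equation}\label{E:value}
4C_v\sum_{x_\Pi=0}I_\Pi(1)=(\Delta\cdot\cT).
\end{equation}
By Lemma \ref{L:finite}-(1), convolving $f$ with a spherical function at a split place outside $\Sigma$ multiplies $I_\Pi$ by the corresponding Hecke eigenvalue. These eigenvalues determine $\Pi$, see \cite{Ramakrishnan}. Hence the Lefschetz formula and (\ref{E:value}) show that
\begin{equation}\label{E:isotypic}
4C_vI_\Pi(1)=\sum_i(-1)^i\tr\big(\cT\mid H^i(X)[\Pi]\big)\qquad\text{if }x_\Pi=0,
\end{equation}
where $H^i(X)[\Pi]$ is the eigenspace for these Hecke operators with the same eigenvalues.

\subsection{Heights and Asai $L$-values}\label{SS:Asai}

\begin{prop}\label{P:Hecke}
Formula (\ref{E:outline}) holds for every $\pi$-admissible $\cT$.
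\end{prop}

\begin{proof}
By (X4) and (\ref{E:value}), the constant $C=4C_v$ is independent of $v$. We differentiate the two expansions of $CI_\mu(s)$ at $s=1$.

On the geometric side, Lemmas \ref{L:trace}-(1) and \ref{L:arch}-(2) give
\begin{equation}\label{E:derivative}
\begin{split}
CI_\mu'(1)={}&\sum_\alpha n(\alpha)\big(\ell(\eta_\alpha)+dc_3+\log D(\alpha)\big)+\sum_\alpha CL(1,\eta_\alpha)m(\alpha)R_\alpha'(1)\\
&+4\sum_v\Str_v\big(\cT\sL\Lambda\,\mu_1(-\square)\big).
\end{split}
\end{equation}
The first line is a finite sum independent of $\mu$. It involves only those $\alpha$ for which $E_\alpha$ is a CM field. For these, $D(\alpha)^4$ is the absolute value of the norm of the discriminant of $\alpha$, so $\log D(\alpha)\in\Lg$.

By the Siegel--Klingen theorem, the non-zero numbers $CL(1,\eta_\alpha)m(\alpha)$ have algebraic ratios. Moreover, $n(\alpha)=CL(1,\eta_\alpha)m(\alpha)R_\alpha(1)$ is algebraic, and it is non-zero for some $\alpha$. So all these numbers are algebraic, and the second sum in (\ref{E:derivative}) lies in $\Lg$.

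Since $\mu'(0)=0$, we have $\mu_1(-\square)=\square^{-1}-\square^{-1}\mu(-\square)$. Replace $\mu(x)$ by $\mu(x)\mu(tx)$ and let $t\to\infty$. The smoothing operator $\square^{-1}\mu(-\square)\mu(-t\square)$ tends to zero in trace norm. We pass to the limit in (\ref{E:derivative}) and then reduce modulo $\Lg$, to obtain
\[
C\sum_{x_\Pi=0}I'_\Pi(1)\equiv\sum_\alpha n(\alpha)\big(\ell(\eta_\alpha)+dc_3\big)+4\sum_v\Str_v(\cT\sL\Lambda\square^{-1}).
\]
By (\ref{E:pairing}) and Lemmas \ref{L:CM}-(1) and \ref{L:trace}-(2), this says that
\begin{equation}\label{E:geometric}
C\sum_{x_\Pi=0}I'_\Pi(1)\equiv d\,\<\Delta,\cT\>+(\Delta\cdot\cT)\big(\ell(\eta)+d(c_3-c_1)\big).
\end{equation}

On the spectral side, (X3) and (\ref{E:isotypic}) give $CI_{\Psi_E}(1)=(\Delta\cdot\cT)\in\Qb^\times$, and $I_\Pi(1)=0$ for the other $\Pi$ with $x_\Pi=0$. By (\ref{E:spectral}), it follows that $CC'J(1)^d\in\Qb^\times$. For $\Pi\neq\Psi_E$ we then have $R_\Pi(1)=0$, so that $CI'_\Pi(1)=CC'J(1)^dR_\Pi'(1)\in\Lg$. For $\Psi_E$ itself,
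\[
CI'_{\Psi_E}(1)\equiv(\Delta\cdot\cT)\big(\ell(\Psi_E,\As^+)+d\,J'(1)/J(1)\big).
\]
Now compare with (\ref{E:geometric}), divide by $d\,(\Delta\cdot\cT)$, and use (\ref{E:factor}).
\end{proof}

\section{Proof of Main Theorem}\label{S:proof}

\begin{prop}\label{P:existence}
There exists a $\pi$-admissible correspondence at some level.
\end{prop}

\begin{proof}
We first show that $J(1)\neq0$. Take a cusp form $f_{u_1}$ with a non-zero regular orbital integral. By weak approximation, there is $\gamma_0\in U(F)$, with polynomial $\alpha_0$, which is regular at $u_0$, is elliptic at infinity, and satisfies $O_{u_1}(\alpha_0,f_{u_1})\neq0$. At the other finite places, take non-negative functions which do not vanish at $\gamma_0$. Only finitely many $\alpha$ contribute to $(\Delta\cdot\cT)$. After shrinking the support of $f_{u_0}$, only $\alpha_0$ contributes. Then $(\Delta\cdot\cT)\neq0$, and (\ref{E:value}) and (\ref{E:spectral}) give $J(1)\neq0$.

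Next we choose $\phi_f$ so that all the factors (\ref{E:local character}) for $\Pi=\Psi_E$ are non-zero at $s=1$. For simple $\phi_u$, the functional $\mathcal Z_u(1,\,\cdot\,,\Phi_u)$ in (\ref{E:local character}) is a multiple of the integral over the mirabolic subgroup. This integral and $\beta_u$ are non-zero, by the theory of the Kirillov model. So a suitable simple $\phi_u$ exists at each non-split place.

At a split place, both functionals are invariant pairings. Hence $J_u(1)$ is a non-zero multiple of the trace of $\Psi_u$ on $\epsilon_1\psi_u$. At $u_1$ we take a truncated matrix coefficient. At $u_0$ we can take a function with regular elliptic support, because the character of a square-integrable representation does not vanish on that set.

By Lemma \ref{L:finite}, the function $\phi_f$ matches some $f$ satisfying (X1) and (X2). By (\ref{E:isotypic}), $\cT(f)$ has non-zero supertrace on $H^*(X)[\Psi_E]$. Finally, convolve $f$ with a $\Qb$-valued spherical Hecke operator at split places outside $\Sigma$ which projects $H^*(X)$ onto $H^*(X)[\Psi_E]$. The result satisfies (X3) and (X4).
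\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The cycles exist by Proposition \ref{P:existence} and Theorem \ref{T:std}. Subtracting the formula of Theorem \ref{T:std} from that of Proposition \ref{P:Hecke} gives the theorem with $c=c_Y-c_X$.
\end{proof}

\section{Heights of special cycles}\label{S:special}

We now prove Theorem \ref{T:std}. Nothing from \S\S\,\ref{S:Hecke}--\ref{S:proof} is used here.

\subsection{Special cycles}\label{SS:special}

Let $V$ be a quadratic space of dimension $6$ over $F$ with discriminant character $\eta$. We assume that it has signature $(4,2)$ at one real place and $(6,0)$ at the others. It is anisotropic, since $d\geq2$. Let $Y/F$ be the Shimura variety of ${\rm GSpin}(V)$ at a neat level, and let $Y_v$ be its complex fiber at $v$.

For $\varphi\in\cS(V(\A_f)^r)$, let $Z(T,\varphi)$ be the special cycles of codimension $r$, see \cite{Kudla}. For non-degenerate $T\in\Sym_r(F)$, the cycle is zero unless $T$ is totally positive. On each $Y_v$ we have the Kudla--Millson theta series \cite{KM}
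\[
\theta(\tau,\varphi)=\sum_T\theta_T(y,\varphi)\,q^T,\qquad y={\rm Im}(\tau).
\]
It is a non-holomorphic modular form of genus $r$ and weight $3$, with values in closed $(r,r)$-forms. Its cohomology class is holomorphic in $\tau$, and its Fourier coefficient at a non-degenerate $T$ is the class of $Z(T,\varphi)$.

Let $\mathcal M$ be the space of holomorphic cusp forms of genus $2$ and parallel weight $3$, for all congruence subgroups. It is a semisimple $\Sp_4(\A_f)$-module, and Fourier coefficients define a $\Qb$-structure on it. Let $\mathcal M[\pi]$ be the sum of the irreducible submodules which have the standard Satake parameters of $\pi$ at almost all places.

For $i=1,2$, let $\varphi_i=\varphi_{i,u_1}\otimes\varphi_{i,u_2}\otimes\varphi_i^{u_1u_2}\in\cS(V(\A_f)^2)$ be $\Qb$-valued, where $u_2\neq u_1$ is some finite place. Put $Z_i=Z(T_i,\varphi_i)$ with $T_i$ totally positive. We call $(Z_1,Z_2)$ \emph{$\pi$-admissible} if:
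\begin{itemize}
\item[(Y1)] $\varphi_{1,u_2}\otimes\varphi_{2,u_2}$ is supported on quadruples with non-degenerate Gram matrix;
\item[(Y2)] under the Weil representation of $\Sp_4(F_{u_1})$, each $\varphi_{i,u_1}$ generates a sum of constituents of $\pi_{u_1}$;
\item[(Y3)] the class of $\theta(\tau,\varphi_1)$ lies in $\mathcal M[\pi]\otimes H^4(Y)$;
\item[(Y4)] $(Z_1\cdot Z_2)\neq0$.
\end{itemize}
Put $\varphi=\varphi_1\otimes\varphi_2$. By (Y1), the cycles meet properly and
\begin{equation}\label{E:product}
Z_1\cdot Z_2=\sum_TZ(T,\varphi).
\end{equation}
Here and below, $T\in\Sym_4(F)$ runs over the non-degenerate matrices with diagonal blocks $T_1,T_2$. The parameter of $\pi_{u_1}$ is irreducible, so $\pi_{u_1}$ is generic and supercuspidal \cite{GT}. Thus (Y2) implies that $\theta(\tau,\varphi_i)$ is cuspidal.

\begin{lemma}\label{L:harmonic}
For $f\in\mathcal M$, the Petersson product $\theta(f,\varphi_i)$ of $\theta(\tau,\varphi_i)$ with $f$ is a primitive harmonic form on $Y_v$. Under (Y2), all the classes $[Z(T_i,\varphi_i)]$ are primitive.
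\end{lemma}

\begin{proof}
At $v$ we use the Fock model, which consists of polynomials in $z\in{\rm M}_{4,2}$ and $w\in{\rm M}_{2,2}$. The coefficients of the Kudla--Millson form are polynomials in $z$ alone, and they transform by $\det^2$ under $\GL_2$. On polynomials in $z$, the raising operators of $\mathfrak{sp}_4$ act by multiplication by the entries of ${}^tzz$, up to a constant. So the form is the sum of a part with pluriharmonic coefficients and a part in the image of the raising operators. The second part contributes nothing to $\theta(f,\varphi_i)$, because $f$ is holomorphic.

The pluriharmonic polynomials of type $\det^2$ form the representation of ${\rm O}(4)$ with highest weight $(2,2)$. No ${\rm SO}(4)$-constituent of it occurs in $\wedge^2(\C^4\otimes\C^2)$. Hence the first part is killed by $\Lambda$. So $\theta(f,\varphi_i)$ is closed, primitive and of type $(2,2)$, and therefore harmonic.

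Under (Y2), the class of $\theta(\tau,\varphi_i)$ is a holomorphic cusp form. It thus equals $\sum_ff(\tau)[\theta(f,\varphi_i)]$, where $f$ runs over an orthonormal basis at a suitable level.
\end{proof}

\subsection{Siegel Eisenstein series}

Let $I_u(s)$ be the degenerate principal series of $\Sp_8(F_u)$ attached to $\eta_u|\cdot|^s$. Consider a holomorphic section $\Phi_s$ of $\bigotimes_uI_u(s)$ whose values are elementary functions. Let $\cE(\tau,s)$ be its Eisenstein series of genus $4$ and parallel weight $3$. Since $F\neq\Q$, a theorem of Shimura \cite[Theorem 7.1]{Shimura83} shows that $\cE(\tau,s)$ is regular at $s=\frac12$, and that $\cE(\tau,\frac12)$ is holomorphic with algebraic Fourier coefficients.

Put
\[
b(s)=L(s+\tfrac52,\eta)\,\zeta_F(2s+1)\,\zeta_F(2s+3).
\]
For totally positive $T$, let $\eta_T$ be the product of $\eta$ and the quadratic character attached to $\det T$. By the Euler product of the Fourier coefficient $\cE_T$ and the asymptotics of confluent hypergeometric functions \cite{Shimura82,Shimura83},
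\begin{equation}\label{E:limit}
e_T(s):=\lim_{y\to\infty}\cE_T(\tau,s)\,q^{-T}=w(s)^d\,{\rm N}(\det T)^{(2s+1)/4}\,\frac{L(s+\frac12,\eta_T)}{b(s)}\,R_T(s).
\end{equation}
Here $R_T$ is elementary, and $w$ is a fixed function, holomorphic and non-zero at $\frac12$. For all other $T$, put $e_T=0$.

Suppose that $\Phi_{1/2}$ is the Siegel--Weil section of $\varphi$. We use the following results of Garc\'ia and Sankaran \cite[\S\S\,2, 4 and 5]{GaS}, for non-degenerate indices only.
\begin{itemize}
\item In each genus, there are Green forms $\mathfrak g(T,y,\varphi)$ for $Z(T,\varphi)$ with curvature $\theta_T(y,\varphi)$.
\item For properly intersecting cycles, and modulo ${\rm im}\,\partial+{\rm im}\,\bar\partial$,
\begin{equation}\label{E:star}
\mathfrak g(T_1,y_1,\varphi_1)*\mathfrak g(T_2,y_2,\varphi_2)=\sum_T\mathfrak g(T,{\rm diag}(y_1,y_2),\varphi).
\end{equation}
\item There is $\kappa\in\Q^\times$, depending only on $Y$, such that in genus $4$
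\begin{align}
\deg Z(T,\varphi)\,q^T&=\kappa\,\cE_T(\tau,\tfrac12),\label{E:SW}\\
\frac12\sum_v\int_{Y_v}\mathfrak g(T,y,\varphi)\wedge c_1(\overline\omega)\cdot q^T&=\kappa\,\big(\cE_T'(\tau,\tfrac12)-e_T'(\tfrac12)\,q^T\big).\label{E:ASW}
\end{align}
\end{itemize}
Formula (\ref{E:SW}) is due to Kudla \cite{Kudla}. Formula (\ref{E:ASW}) is stated in \cite{GaS} for flat sections. Its right side does not depend on the extension of $\Phi_{1/2}$, because a change of extension adds the same multiple of $q^T$ to both terms.

Assume (Y1) and (Y2). We choose the extension as follows. By (Y1), the section at $u_2$ is compactly supported in the big Bruhat cell. There it is given by the Fourier transform of a function supported on non-degenerate symmetric matrices, and we keep it independent of $s$ in this coordinate. Then $\cE_T(\tau,s)=0$ for all degenerate $T$ and all $s$.

At $u_1$, we take the flat extension and apply, for each factor of $\Sp_4\times\Sp_4$, the Bernstein projector onto the constituents of $\pi_{u_1}$. Elsewhere we take flat sections. Then the restriction $\cE(\tau_1,\tau_2,s)$ is cuspidal in both variables for all $s$. Let $\cE^{\rm hol}(s)$ be its orthogonal projection to $\mathcal M\otimes\mathcal M$.

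\begin{prop}\label{P:holomorphic}
The $(T_1,T_2)$-th Fourier coefficient of $\kappa\,\cE^{\rm hol}(\frac12)$ is $(Z_1\cdot Z_2)$. That of $\kappa\,(\cE^{\rm hol})'(\frac12)$ is
\[
a(T_1,T_2)+\kappa\sum_Te_T'(\tfrac12),\qquad\text{where}\quad a(T_1,T_2)=\frac12\sum_v\int_{Z_{2,v}}g_{Z_1}\wedge c_1(\overline\omega).
\]
\end{prop}

\begin{proof}
The first assertion follows from (\ref{E:product}) and (\ref{E:SW}). For the second, let $T_1,T_2$ be any non-degenerate matrices. Write $\mathfrak g_i$ and $\theta_i$ for the corresponding Green forms and curvatures, and put $\varpi=c_1(\overline\omega)$.

By (\ref{E:Green}), we may take $g_{Z_1}=\mathfrak g_1+\cG\theta_1-H\mathfrak g_1$. By Lemma \ref{L:harmonic}, we have $H\theta_i\wedge\varpi=0$. Using $\delta_{Z_2}=\theta_2-dd^c\mathfrak g_2$, we obtain on each $Y_v$
\begin{align*}
\int_{Z_2}g_{Z_1}\wedge\varpi&=\int_{Z_2}\mathfrak g_1\wedge\varpi+\int\cG\theta_1\wedge\theta_2\wedge\varpi+\int(\theta_1-H\theta_1)\wedge\mathfrak g_2\wedge\varpi\\
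&=\int(\mathfrak g_1*\mathfrak g_2)\wedge\varpi+\int\cG\theta_1\wedge\theta_2\wedge\varpi .
\end{align*}
The left side is independent of $y_1,y_2$, and it vanishes unless $T_1$ and $T_2$ are totally positive. Put
\[
B(\tau_1,\tau_2)=\frac12\sum_v\int_{Y_v}\cG\theta(\tau_1,\varphi_1)\wedge\theta(\tau_2,\varphi_2)\wedge\varpi .
\]
This is a cuspidal modular form of moderate growth and weight $3$ in each variable. By (\ref{E:star}) and (\ref{E:ASW}), the coefficient of $q_1^{T_1}q_2^{T_2}$ in
\[
\mathcal H=\kappa\,\cE'(\tau_1,\tau_2,\tfrac12)+B(\tau_1,\tau_2)
\]
is $a(T_1,T_2)+\kappa\sum_Te_T'(\frac12)$.

Suppose now that $T_1$ or $T_2$ is degenerate. Then the coefficient of $B$ vanishes, by (Y1) and anisotropy. A non-degenerate $T$ with such a block is indefinite at all $d\geq2$ real places, so $\cE_T$ vanishes to order at least $2$ at $s=\frac12$. Hence the coefficient of $\mathcal H$ is zero.

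Thus all coefficients of $\mathcal H$ are independent of $y_1,y_2$, and $\mathcal H\in\mathcal M\otimes\mathcal M$. Finally, $B$ is orthogonal to $\mathcal M\otimes\mathcal M$, because $\cG\theta(f,\varphi_1)=0$ by Lemma \ref{L:harmonic}. Therefore $\mathcal H=\kappa\,(\cE^{\rm hol})'(\frac12)$.
\end{proof}

\subsection{Heights and standard $L$-values}

Write $\cE^{\rm hol}(s)=\sum_\sigma\cE_\sigma(s)$ according to the isomorphism class $\sigma$ of the $\Sp_4(\A_f)$-module in the first variable. The sum is finite, and each $\sigma_{u_1}$ is a constituent of $\pi_{u_1}$.

In particular $\sigma_{u_1}$ is generic. The non-tempered local Arthur packets of $\Sp_4$ have no generic member, so $\sigma$ has a generic Arthur parameter. It is therefore tempered, by \cite{Arthur,Caraiani}. The standard parameter of $\pi_{u_1}$ does not contain $\eta_{u_1}=\mathbf 1$. So the global parameter does not contain $\eta$, and $L(s,\sigma,\std\otimes\eta)$ is finite and non-zero at $s=1$.

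The basic identity of the doubling method \cite{PSR} reads
\begin{equation}\label{E:doubling}
\cE_\sigma(s)=z(s)^d\,\frac{L^\Sigma(s+\frac12,\sigma,\std\otimes\eta)}{b^\Sigma(s)}\;j_\sigma\big(\mathcal Z_\sigma(s,\Phi_s)\big).
\end{equation}
Here $\mathcal Z_\sigma=\bigotimes_u\mathcal Z_{\sigma_u}$ is the product of the doubling integrals at the finite places in $\Sigma$. We view $\mathcal Z_{\sigma_u}(s,\,\cdot\,)$ as an equivariant map $I_u(s)\to\sigma_u\boxtimes\sigma_u'$, where $\sigma_u'$ is a conjugate of the contragredient of $\sigma_u$. The linear map $j_\sigma$ is injective and independent of $s$. The archimedean integral $z(s)$ is a fixed function. Its value at $\frac12$ is a non-zero multiple of the squared $L^2$-norm of a matrix coefficient of the discrete series of weight $3$.

By temperedness, $\mathcal Z_{\sigma_u}$ converges near $s=\frac12$. It is non-zero at $s=\frac12$, as sections supported in the open orbit show, and hence surjective. With respect to models over $\Qb$, the coordinates of $\mathcal Z_\sigma(s,\Phi_s)$ are elementary. This follows from the asymptotic expansion of matrix coefficients, as in \cite[\S\,5.3]{Chen}.

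\begin{lemma}\label{L:regular}
Let $u$ be a finite place at which $\sigma_u$ is generic. If $\mathcal Z_{\sigma_u}(\frac12,\,\cdot\,)$ is non-zero on the Siegel--Weil sections of $V_u$, then it is non-zero on the section of a function $\varphi_{1,u}\otimes\varphi_{2,u}$ which is supported on quadruples with non-degenerate Gram matrix.
\end{lemma}

\begin{proof}
See \S\,\ref{SS:regular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:std}]
Let $(Z_1,Z_2)$ be $\pi$-admissible, and differentiate (\ref{E:doubling}) at $s=\frac12$.

The derivative of $\mathcal Z_\sigma(s,\Phi_s)$ has the form $\sum_p\log p\cdot z_p$, with vectors $z_p$ defined over $\Qb$. By surjectivity, $z_p=\mathcal Z_\sigma(\frac12,\Phi^{(p)})$ for a $\Qb$-valued section $\Phi^{(p)}$, which we may take to be fixed by the projectors at $u_1$. So the contribution of $z_p$ is $\log p$ times the $\sigma$-component of the restricted Eisenstein series of $\Phi^{(p)}$ at $s=\frac12$. By Shimura's theorem, this component has algebraic Fourier coefficients. Hence the derivative of $\mathcal Z_\sigma$ contributes only Fourier coefficients in $\Lg$.

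By (Y3), $\cE_\sigma(\frac12)=0$ unless $\sigma$ occurs in $\mathcal M[\pi]$. Thus Proposition \ref{P:holomorphic} gives
\[
a(T_1,T_2)+\kappa\sum_Te_T'(\tfrac12)\equiv(Z_1\cdot Z_2)\left(\ell(\pi,\std\otimes\eta)-\frac{b'}{b}(\tfrac12)+d\,\frac{z'}{z}(\tfrac12)\right).
\]

Next, $\kappa\,e_T(\frac12)=\deg Z(T,\varphi)$, and this is non-zero for some $T$ by (Y4). By the Siegel--Klingen theorem, it follows that $\kappa\,w(\frac12)^dL(1,\eta_T)/b(\frac12)$ is algebraic for all totally positive $T$. So (\ref{E:limit}) gives
\[
\kappa\,e_T'(\tfrac12)\equiv\deg Z(T,\varphi)\left(\ell(\eta_T)-\frac{b'}{b}(\tfrac12)+d\,\frac{w'}{w}(\tfrac12)\right).
\]
A point $x$ of $Z(T,\varphi)$ comes from a negative plane with discriminant character $\eta_T$. Hence $\ell(\eta_T)\equiv d\,h(x)-dc_2$ by Lemma \ref{L:CM}-(2). Now sum over $T$, and use (\ref{E:product}) and (\ref{E:pairing}). The terms $b'/b$ cancel, and we obtain
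\[
d\,\<Z_1,Z_2\>\equiv(Z_1\cdot Z_2)\big(\ell(\pi,\std\otimes\eta)+dc_Y\big),\qquad c_Y=c_2+\frac{z'}{z}(\tfrac12)-\frac{w'}{w}(\tfrac12).
\]

It remains to construct a $\pi$-admissible pair. Let $\sigma\subset\mathcal M[\pi]$ come from the restriction of $\pi$ to $\Sp_4$. By \cite{KR}, $I_u(\frac12)$ is the sum of the spaces $R(V_u^\pm)$ of Siegel--Weil sections of the two quadratic spaces of dimension $6$ and character $\eta_u$. So we can choose $V_u$ such that $\mathcal Z_{\sigma_u}(\frac12,\,\cdot\,)$ is non-zero on $R(V_u)$. For almost all $u$, the unramified space has this property.

At $u_1$ both spaces have this property; we argue as in \cite[Lemma 2.2]{Chen}. If one of them failed, then by \cite{KR} the integral would factor through $R(V_0)$ for a space $V_0$ of dimension $4$ and trivial discriminant. Then $\pi_{u_1}$ would have a non-zero theta lift to ${\rm GO}(V_0)$, and its parameter would be reducible \cite{GT}, contrary to our hypothesis. We can therefore choose $V_{u_1}$ so that the local spaces come from a global space $V$ with the required signatures.

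Now choose $\Qb$-valued $\varphi_{1,u},\varphi_{2,u}$ with non-zero doubling integrals. At $u_1$ we may apply the Bernstein projectors, which gives (Y2). Let $u_2$ be a place where $\sigma$ is unramified. Then $\sigma_{u_2}$ is generic, being tempered, and Lemma \ref{L:regular} gives (Y1). Apply to $\varphi_1$ a spherical Hecke operator outside $\Sigma$ which projects the cusp forms of the relevant level onto $\mathcal M[\pi]$. This gives (Y3). By (\ref{E:doubling}), we have $\cE_\sigma(\frac12)\neq0$. So (Y4) holds for some $T_1,T_2$, by Proposition \ref{P:holomorphic}.
\end{proof}

\section{Local zeta integrals}\label{S:local}

\subsection{Matching at finite places}\label{SS:finite}

We prove Lemma \ref{L:finite}. At a split place, write $\eta'=(\chi,\chi^{-1})$. The relation $\bar\delta=\delta\det\gamma^{-3}$ gives $\epsilon_1=\chi(\det\gamma)^{-1}$, and (1) follows. At $u_0$, the characteristic polynomial is, on both sides, a surjective submersion from the regular elliptic set onto the set of irreducible polynomials. So on both sides the densities are exactly the locally constant functions of compact support on this set. This proves (2).

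Let $u$ be non-split. For simple $\phi_u$, the function $Z_u(\,\cdot\,,1,\phi_u)$ is a positive rational multiple of the density of the push-forward of $\psi_u(\gamma)\epsilon_1(\gamma,e)\,d\gamma$. Now $\epsilon_1(\gamma,e)$ is the Jacquet--Rallis transfer factor for the action of $\GL_3$ on $S$.

Let $U^\pm$ be the unitary groups of the two hermitian spaces of dimension $4$, with $U^+=U$ over $F_u$. The quotient $Q$ of $S$ by $\GL_3$ is also the quotient of $U^\pm$ by the stabilizer of a vector of norm one. Each regular semisimple point of $Q(F_u)$ lies under exactly one orbit in $S(F_u)$, and under exactly one orbit in $U^+(F_u)\sqcup U^-(F_u)$. These orbits are free. Over $E_u$, all three actions become the action of $\GL_3$ on $\GL_4$. So the gauge forms induce proportional measures on $Q(F_u)$.

Consequently, a Jacquet--Rallis matching of $\psi_u$ with a pair $(f^+,f^-)$ says the following, after rescaling. The push-forward of $\psi_u\epsilon_1(\,\cdot\,,e)\,d\gamma$ to $Q(F_u)$ is the sum of the push-forwards of $f^+dg$ and $f^-dg$. We push this identity forward to $A(F_u)$.

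Matching functions exist in both directions, by Zhang \cite{Zhang1}. Applying this to $(f_u,0)$ proves the first half of (3). For the converse, we transfer $f^-$ stably to the quasi-split group $U^+$, see \cite{Waldspurger}. The fundamental lemma of Yun and Gordon \cite{Yun} proves (4) up to a constant. The constant is $1$, as one sees at a polynomial with separable reduction.

Finally, the matching conditions are linear equations with algebraic coefficients. Applying a $\Qb$-linear projection $\C\to\Qb$ to the values gives the last assertion. \qed

\subsection{Archimedean integrals}\label{SS:arch}

We prove Lemma \ref{L:arch}.

(1) On symmetric matrices, $\gamma\mapsto\delta(\gamma,\xi)$ is a polynomial of degree $6$. Each of its isotypic components under $\GL_4$ is quartic in $\xi$ and transforms by $\det$ under ${\rm O}(4)$ acting on $(\gamma,\xi)$. On diagonal $\gamma$, such a function is odd in each $\xi_i$ and alternating in the eigenvalues. So it is a multiple of $\xi_1\xi_2\xi_3\xi_4\prod_{i<j}(t_i-t_j)$, and the component is a multiple of $\delta$. Thus $\delta$ is isotypic.

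The weight $(6,4,2,0)$ occurs in $\delta$. No higher weight occurs in the module it generates, because for real symmetric $\gamma$ we have $|\delta|\ll\|\gamma\|\cdot\|\wedge^2\gamma\|\cdot\|\wedge^3\gamma\|\cdot|\xi|^4$, and this bound is stable under $\GL_4(\R)$. On $S_c$ we have $\bar\delta\det\gamma^2=\delta\det\gamma^{-1}$. The factors $\det\gamma^{-1}$ and $\eta'(\det g)$ make the center act trivially, and so shift the highest weight to $(3,1,-1,-3)$.

(2) Let $\mathcal P$ be the algebra of Laurent polynomials in the roots which are symmetric at each real place. It separates the points of $A(F_\infty)$ and is stable under complex conjugation. Hence a finite measure of compact support is determined by its values on $\mathcal P$. We compute these values on both sides.

The Weyl integration formula for $S_c$ has density $D$. For diagonal $\gamma\in S_c$, we have $|\delta|=D\,|\xi_1\xi_2\xi_3\xi_4|$. Hence the push-forward of $\phi^\circ\epsilon_s=|\delta|^se^{-\pi|\xi|^2}d_c\gamma$ is
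\[
m_s=\left(\frac{\Gamma_\R(s+1)}{\Gamma_\R(2)}\right)^{4d}D^{s-1}\,m,\qquad\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2).
\]

We next compute the action of $\Omega$, at one real place. The manifold $S(\R)$ is a real form of the variety $\GL_4(\C)$, and $\Omega$ is the restriction of the bi-invariant Casimir operator. Put $\partial^2=\sum_j\partial_{\theta_j}^2-\frac14(\sum_j\partial_{\theta_j})^2$. On functions of $(\gamma,\xi)$ which are invariant under $\mathfrak{sl}_4$, the radial part of $\Omega$ along the diagonal torus is
\[
D^{-1}\Big(-\partial^2-5+\sum_{i\neq j}|t_i-t_j|^{-2}\,\xi_i\partial_{\xi_j}\,\xi_j\partial_{\xi_i}\Big)D ,
\]
where $5$ is the squared length of the half sum of the positive roots. This is the formula used by Etingof--Frenkel--Kirillov \cite{EFK} to realize Jack polynomials.

Locally on $\delta\neq0$, the function $\epsilon_s$ is a constant times $\delta^{s-1}$ times a power of $\det\gamma$. Powers of $\det\gamma$ commute with $\Omega$. The operator $\xi_i\partial_{\xi_j}\xi_j\partial_{\xi_i}$ multiplies $(\xi_1\xi_2\xi_3\xi_4)^{s-1}$ by $s(s-1)$. So for $p\in\mathcal P$,
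\begin{equation}\label{E:radial}
\Omega(\epsilon_sp)=\epsilon_s\cD_sp,
\end{equation}
where
\begin{align*}
\cD_s&=D^{-s}\big(-\partial^2+s(s-1)\cV-5\big)D^s\\
&=-\partial^2+s\sum_{i<j}\frac{t_i+t_j}{t_i-t_j}(t_i\partial_{t_i}-t_j\partial_{t_j})+5(s^2-1).
\end{align*}
With the second expression, (\ref{E:radial}) is an algebraic identity, so it holds wherever $\delta\neq0$. For ${\rm Re}(s)>3$ it holds everywhere, since $\epsilon_s$ is then of class $C^2$. The second expression also shows that $\cD_s$ acts locally finitely on $\mathcal P$, and polynomially in $s$. From now on we sum $\cD_s$ over the real places.

On each alcove, $D$ is the Weyl denominator up to a constant, so $-\partial^2D=5D$. For ${\rm Re}(s)>1$ we can integrate by parts without boundary terms, and we get
\begin{equation}\label{E:potential}
m_s(\cD_sp)=s(s-1)\,m_s(\cV p).
\end{equation}

By (\ref{E:radial}), the pairings of $\cos(r\sqrt{-\Omega})\phi^\circ$ with the functions $\epsilon_sp$ solve a finite linear system of ordinary differential equations in $r$. Solving it shows that $\<\mu(\Omega)\phi^\circ,\epsilon_sp\>=m_s(\mu(\cD_s)p)$. Since $\mu(x)=1+x\mu_1(x)$, formula (\ref{E:potential}) yields
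\[
\<\mu(\Omega)\phi^\circ,\epsilon_sp\>=m_s(p)+s(s-1)\,m_s\big(\cV\cdot\mu_1(\cD_s)p\big).
\]
Both sides continue analytically from ${\rm Re}(s)>3$ to a neighborhood of $s=1$. The value at $s=1$ is $m(p)$. With $c_3=4\Gamma_\R'(2)/\Gamma_\R(2)$, the derivative is
\begin{equation}\label{E:moment}
m\big((dc_3+\log D)p\big)+\sum_vm\big(\cV_v\cdot\mu_1(\cD_1)p\big).
\end{equation}

We turn to the ball. The operators $1$ and $\sL\Lambda$ are given by measures on ${\rm U}(3)\times{\rm U}(1)$. At an element with eigenvalues $(t_1,t_2,t_3;t_4)$, their supertraces on $\wedge\mathfrak p_\C^*$ are
\[
\prod_{i\leq3}|t_i-t_4|^2\qquad\text{and}\qquad\sum_{j\leq3}\ \prod_{i\leq3,\,i\neq j}|t_i-t_4|^2 .
\]
Applying the Weyl integration formula and symmetrizing, we find
\[
O_v(1)=4m,\qquad O_v(\sL\Lambda)=\cV_v\,m .
\]
The operator $\sL\Lambda\,\mu_1(-\square)$ has order $-2$. It is properly supported, because $\mu_1(-r^2)$ has exponential type. So $O_v(\sL\Lambda\,\mu_1(-\square))$ is a finite measure of compact support. On the group, $\Omega$ acts on $\mathcal P$ by $\cD_1$. The same argument with the wave equation therefore gives
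\[
O_v\big(\sL\Lambda\,\mu_1(-\square)\big)(p)=m\big(\cV_v\cdot\mu_1(\cD_1)p\big).
\]
Comparison with (\ref{E:moment}) proves the asserted identities as identities of measures. All the densities are continuous at separable $\alpha$, so the identities hold pointwise. \qed

\subsection{Doubling integrals with regular support}\label{SS:regular}

We prove Lemma \ref{L:regular}, and omit $u$ from the notation. By hypothesis, we have a surjective map $\lambda:\cS(V^2)\otimes\cS(V^2)\to\sigma\boxtimes\sigma'$ which is ${\rm O}(V)$-invariant and $\Sp_4\times\Sp_4$-equivariant. A function supported on non-degenerate quadruples is a sum of pure tensors with the same property. So suppose, for a contradiction, that $\lambda$ kills all such functions.

We first note that a smooth representation $N$ of $\Sp_4$ is trivial if it has no non-degenerate Fourier coefficient along the Siegel radical. Indeed, take a non-trivial character of a long root group. The corresponding Fourier--Jacobi module of $N$ is a genuine representation of ${\rm Mp}_2$ with no Whittaker quotient, so it is zero. Hence the long root groups act trivially, and they generate $\Sp_4$.

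In particular, $\sigma'$ has a non-zero Fourier coefficient at some non-degenerate $T_2$. The pairs in $V^2$ with Gram matrix $T_2$ form one ${\rm O}(V)$-orbit. Fix such a pair, let $V_0$ be its span, and write $V=V_0\oplus V_1$ orthogonally. By Frobenius reciprocity, $\lambda$ gives a non-zero $\Sp_4$-map
\[
\lambda':\cS(V_0^2)\otimes\cS(V_1^2)\longrightarrow\sigma .
\]
It kills $\cS(V_0^2)\otimes\cS_0$, where $\cS_0$ is the space of functions supported on non-degenerate pairs in $V_1^2$.

So $\lambda'$ factors through $\cS(V_0^2)\otimes N$, where $N$ is the quotient of $\cS(V_1^2)$ by the subrepresentation generated by $\cS_0$. This $N$ has no non-degenerate Fourier coefficient, and hence is trivial. Therefore $\sigma$ is a quotient of $\cS(V_0^2)$. But $\cS(V_0^2)$ has no Whittaker functional, since a non-degenerate plane contains no non-zero isotropic vector orthogonal to an anisotropic one. This contradicts the genericity of $\sigma$. \qed

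\begin{thebibliography}{99}

\bibitem{Arthur} J. Arthur, \emph{The endoscopic classification of representations}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem{BBK} J. H. Bruinier, J. I. Burgos Gil, and U. K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. 139 (2007).

\bibitem{Caraiani} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem{CLZ} R. C. Chen, W. Lu, and W. Zhang, \emph{Faltings heights and subleading terms of adjoint $L$-functions}, work in progress; lecture by R. C. Chen at ``Gross--Zagier 40 years later'', August 2026.

\bibitem{Chen} S.-Y. Chen, \emph{Algebraicity of critical values of adjoint $L$-functions for $\GSp_4$}, arXiv preprint, February 2021.

\bibitem{CI} S.-Y. Chen and A. Ichino, \emph{On Petersson norms of generic cusp forms and special values of adjoint $L$-functions for $\GSp_4$}, arXiv:1902.06429.

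\bibitem{Clozel90} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{Clozel91} L. Clozel, \emph{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes autoduales de $\GL(n)$}, Publ. Math. IH\'ES 73 (1991).

\bibitem{EFK} P. Etingof, I. Frenkel, and A. Kirillov, Jr., \emph{Spherical functions on affine Lie groups}, Duke Math. J. 80 (1995).

\bibitem{Flicker} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).

\bibitem{FM} M. Furusawa and K. Morimoto, \emph{On the Gross--Prasad conjecture with its refinement for $({\rm SO}(5),{\rm SO}(2))$ and the generalized B\"ocherer conjecture}, Compos. Math. 160 (2024).

\bibitem{GT} W. T. Gan and S. Takeda, \emph{The local Langlands conjecture for $\GSp(4)$}, Ann. of Math. 173 (2011).

\bibitem{GaS} L. Garc\'ia and S. Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).

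\bibitem{GiS} H. Gillet and C. Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES 72 (1990).

\bibitem{JZ} H. Jacquet and D. Zagier, \emph{Eisenstein series and the Selberg trace formula II}, Trans. Amer. Math. Soc. 300 (1987).

\bibitem{Kottwitz} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem{Kudla} S. Kudla, \emph{Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. 86 (1997).

\bibitem{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem{KR} S. Kudla and S. Rallis, \emph{Ramified degenerate principal series representations for $\Sp(n)$}, Israel J. Math. 78 (1992).

\bibitem{LMM} E. Lapid, Z. Mao, and K. Morimoto, \emph{Whittaker coefficients of cuspidal representations of symplectic and even orthogonal groups}, arXiv:2612.17567.

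\bibitem{Milne} J. S. Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{PSR} I. Piatetski-Shapiro and S. Rallis, \emph{$L$-functions for the classical groups}, in Lecture Notes in Math. 1254, Springer, 1987.

\bibitem{Ramakrishnan} D. Ramakrishnan, \emph{A mild Tchebotarev theorem for $\GL(n)$}, J. Number Theory 146 (2015).

\bibitem{Shimura82} G. Shimura, \emph{Confluent hypergeometric functions on tube domains}, Math. Ann. 260 (1982).

\bibitem{Shimura83} G. Shimura, \emph{On Eisenstein series}, Duke Math. J. 50 (1983).

\bibitem{Waldspurger} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).

\bibitem{Wang} Z. Wang, \emph{Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.

\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).

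\bibitem{Yun} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J. Gordon, Duke Math. J. 156 (2011).

\bibitem{Zhang1} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).

\bibitem{Zhang2} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014).

\end{thebibliography}

\end{document}
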